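\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Transversality of smooth CR mappings]{Transversality and finiteness of smooth CR mappings with compact fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hopf lemma for smooth CR mappings $h\colon M\to M'$ between smooth generic submanifolds of the same dimension in $\C^N$. It holds in every CR codimension and requires no convexity, no finite type condition, and no hypothesis on the Taylor series of $h$. If $M$ is minimal at $p$ and $h$ is finite-to-one, then $h$ is CR transversal at $p$ and its Taylor series is a finite formal mapping. When $M$ is everywhere minimal, it suffices that $h$ have generic full rank and compact fibers. An example shows that compactness cannot be omitted.

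For compact connected hypersurfaces even minimality is unnecessary: every smooth CR mapping whose Jacobian is not identically zero is transversal and finite at all points. In particular, the Hopf lemma holds for every proper holomorphic mapping between smoothly bounded domains that is smooth up to the boundary.
\end{abstract}
\maketitle

\section{Introduction}

Many results on the regularity and rigidity of CR mappings begin with the fact that a normal derivative does not vanish. For pseudoconvex hypersurfaces this is supplied by the classical Hopf lemma. Without pseudoconvexity, and in higher CR codimension, there may be no plurisubharmonic function to which that lemma applies. The purpose of this paper is to show that a topological condition on the fibers of the mapping can take the place of such a function.

Let $M,M'\subset\C^N$ be smooth (i.e.\ $C^\infty$) generic submanifolds of the same dimension. A smooth CR mapping $h\colon M\to M'$ is \emph{CR transversal} at $p\in M$ if
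\begin{equation}\label{trans}
T^c_{p'}M'+dh(T_pM)=T_{p'}M',\qquad p':=h(p),
\end{equation}
where $T^c$ denotes the complex tangent space. It has \emph{finite multiplicity} $\mu$ at $p$ if the components of the Taylor series of $h-p'$ generate an ideal of finite codimension $\mu$ in $\C[[Z-p]]$. The other notions used in this introduction are recalled in Section \ref{prelim}.

Earlier work on \eqref{trans} is of two kinds. The first is algebraic. Following \cite{BR90} and \cite{ER06}, Ebenfelt and Son \cite{ES10} proved that $h$ is CR transversal at a point of finite type if the Taylor series of its Jacobian $\jac h$ is nonzero. For targets of higher dimension, see \cite{BER07}, \cite{ES12}, and the recent paper \cite{HZZ}. As is pointed out in \cite{ES12}, to apply such theorems to a smooth CR mapping one must impose their hypotheses on its Taylor series. This is a real restriction, because a nonzero smooth CR function can be flat (vanish to infinite order) at a point, even on the sphere.

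Results of the second kind make no such assumption. They cover pseudoconvex hypersurfaces \cite{F78}, minimally convex target hypersurfaces \cite{BR93}, CR homeomorphisms \cite{CR94}, \cite{CR98}, and proper mappings of real-analytic domains \cite{HP96}. Closest to the present paper is the theorem of Baouendi, Huang, and Rothschild \cite{BHR95}: if $M$ is a connected orientable \emph{hypersurface} that is \emph{essentially finite} at every point, $\jac h\not\equiv0$, and $h^{-1}(p')$ is compact, then $h$ is transversal at $p$. Our main result holds in every codimension and replaces essential finiteness by minimality, which is not a condition on any jet of $M$.

\begin{theorem}\label{main}
Let $M,M'\subset\C^N$ be smooth generic submanifolds of the same dimension, $h\colon M\to M'$ a smooth CR mapping, and $p\in M$. Let $K$ be the connected component of $h^{-1}(h(p))$ containing $p$. Assume that $K$ is compact, that $M$ is minimal at each point of $K$, and that the germ of $\jac h$ at $p$ is not zero. Then $h$ is CR transversal and of finite multiplicity at $p$. In particular, $K=\{p\}$.
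\end{theorem}

For holomorphic mappings, topological and algebraic finiteness are equivalent by the Nullstellensatz. Theorem \ref{main} gives the same equivalence for smooth CR mappings.

\begin{corollary}\label{finite}
Let $h\colon M\to M'$ be a smooth CR mapping between smooth generic submanifolds of the same dimension in $\C^N$, and let $M$ be minimal at $p$. Then $h$ is finite-to-one near $p$ if and only if it has finite multiplicity at $p$. In that case $h$ is CR transversal at $p$.
\end{corollary}

Minimality cannot be dropped, as is shown by the mapping $(z,w)\mapsto(z,w^3)$ of the hyperplane $\im w=0$ to itself. Nor can the equality of dimensions: \cite[Example 1.2]{ES12} is a non-transversal embedding of one hyperquadric into another. The next example shows that compactness of $K$ is needed as well, even at points of finite type.

\begin{example}\label{ex}
Let $E(w)=\chi(w/|w|)\exp(-(-iw)^{-1/3})$, $E(0)=0$. Here the principal branch is used, and $\chi$ is a smooth function on the unit circle that vanishes near $-i$ and equals $1$ where $\im w\ge-1/2$. Define hypersurfaces near $0\in\C^3$ by
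\begin{align*}
M&:\quad \im w=|z_1|^2+|w|^{-2}\im\big(z_2E(w)\big),\\
M'&:\quad \im W_3=|W_2|^2\big(\im W_2-|W_1|^2\big).
\end{align*}
We claim that $M$ is smooth and of finite type, and that $h=(z_1,w,z_2E(w))$ is a smooth CR mapping of $M$ into $M'$ with $\jac h\not\equiv0$ which is not transversal at $0$. Its fiber through $0$ is the $z_2$-axis. The claim is verified in Section \ref{example}.
\end{example}

A compact hypersurface may contain open Levi-flat pieces, where Theorem \ref{main} says nothing. Nevertheless, the conclusion persists at all of its points.

\begin{theorem}\label{compact}
Let $M\subset\C^N$, $N\ge2$, be a compact connected smooth real hypersurface, $M'\subset\C^N$ any smooth real hypersurface, and $h\colon M\to M'$ a smooth CR mapping with $\jac h\not\equiv0$. Then $h$ is CR transversal and of finite multiplicity at every point. Moreover, $h(M)$ is a compact component of $M'$, and $h$ extends to a proper holomorphic mapping between the domains bounded by $M$ and $h(M)$.
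\end{theorem}

Applying this to each boundary component, we obtain the following statement. It was proved in \cite[Theorem 2]{BHR95} for essentially finite boundaries.

\begin{corollary}\label{proper}
Let $D,D'\subset\C^N$, $N\geq 2$, be arbitrary bounded domains with smooth boundary, and $H\colon D\to D'$ a proper holomorphic mapping that is smooth on $\overline D$. Then $H$ is finite-to-one on $\overline D$, and for some $C>0$
\[
C^{-1}\dist(Z,\partial D)\le\dist(H(Z),\partial D')\le C\dist(Z,\partial D),\qquad Z\in D.
\]
\end{corollary}

Once transversality and finite multiplicity are known, the local theory of finite holomorphic mappings carries over. Denote by $\mathcal{CR}_p(M)$ the ring of germs at $p$ of smooth CR functions on $M$.

\begin{theorem}\label{structure}
In the situation of Theorem \ref{main} or Theorem \ref{compact}, let $\mu$ be the multiplicity of $h$ at $p$.
\begin{enumerate}
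\item[(a)] There are arbitrarily small neighborhoods $U$ of $p$ and $U'$ of $p'$ such that $h\colon U\to U'$ is proper, open, and surjective. Each fiber has at most $\mu$ points, and each regular fiber has exactly $\mu$.
\item[(b)] Via composition with $h$, the ring $\mathcal{CR}_p(M)$ is a free module of rank $\mu$ over $\mathcal{CR}_{p'}(M')$.
\end{enumerate}
\end{theorem}

For injective $h$, part (a) forces $\mu=1$. This recovers the theorem of Chirka and Rea \cite{CR98} that a smooth CR homeomorphism is a diffeomorphism at minimal points.

We close this introduction with an outline of the proof. As in \cite{ES10}, we start from the fact that the non-transversality locus is the zero set of a real factor of $\jac h$. Formal factorization gives too little at points of infinite type. In Section \ref{locus} we replace it by a differential inequality, which shows that the locus is a union of CR orbits wherever $\jac h$ is not flat. It remains to exclude flatness. For this we use symmetric functions of the fibers, an idea that goes back to \cite{BC82}, \cite{DF82} and also appears in \cite{BHR95}. The essential point is that these functions extend to a wedge containing the image of a wedge at $p$, \emph{whether or not $h$ is transversal}. This follows from Tumanov's theory of defects, which was applied to mappings in \cite{BR93} and \cite{CR94}. Our method does not reach noncompact fibers, and we do not know whether an example like Example \ref{ex} exists in $\C^2$ with $M$ minimal.

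\section{Preliminaries}\label{prelim}

Here we fix notation and state the known results that we use; a general reference is \cite{BER99}. Throughout, $M$ and $M'$ have codimension $d\geq1$ and CR dimension $n=N-d\ge1$. The letters $c,C$ denote positive constants that may change from line to line.

If $u$ is a smooth CR function on $M$, then $du=\sum_j(\partial_ju)\,dZ_j$ for unique smooth CR functions $\partial_ju$. The Taylor series of $u$ at $p$ is $\sum\partial^\alpha u(p)(Z-p)^\alpha/\alpha!$. It is zero exactly when $u$ is flat at $p$. It is also the Taylor series of an almost holomorphic extension $\tilde u$, i.e.\ a smooth extension for which $\bar\partial\tilde u$ is flat along $M$. For a CR mapping $h\colon M\to M'$ we put
\[
h':=(\partial_jh_i),\qquad J:=\jac h:=\det h'.
\]
The complex linear map $h'(q)$ restricts to $dh$ on $T_qM$.

Choose locally a complex frame of $T^cM$ and $d$ real vector fields spanning a complement of $T^cM$ in $TM$. Together they form a complex basis of $\C^N$. Do the same for $M'$. In these bases $h'$ is block triangular, with a complex $n\times n$ block and a \emph{real} $d\times d$ block on the diagonal. Let $a$ be the determinant of the real block. Then
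\begin{equation}\label{factor}
J=ab,\qquad a\text{ smooth and real},\quad b\text{ smooth}.
\end{equation}
The real Jacobian of $h$ is $a|b|^2$ times a nonvanishing function, so the regular points of $h$ are those where $J\ne0$. Also, \eqref{trans} is equivalent to $a(p)\ne0$, and to
\begin{equation}\label{trans2}
T^c_{p'}M'+h'(p)\C^N=\C^N.
\end{equation}
If this holds and $\rho'$ is an $\R^d$-valued defining function of $M'$, then $\rho'\circ\tilde h$ is a defining function of $M$ near $p$. Thus
\begin{equation}\label{distance}
\dist(\tilde h(Z),M')\ge c\dist(Z,M)\quad\text{near }p.
\end{equation}

Suppose that $h$ has finite multiplicity $\mu$ at $p$. The ideal in question then contains $\mathfrak m^\mu$, where $\mathfrak m$ is the maximal ideal, and hence
\begin{equation}\label{loj}
|\tilde h(Z)-p'|\ge c|Z-p|^\mu\quad\text{near }p.
\end{equation}
The multiplicity at nearby points is at most $\mu$, by semicontinuity of the codimension modulo $\mathfrak m^{\mu+1}$ and Nakayama's lemma. Therefore $h$ is finite-to-one near $p$.

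The \emph{CR orbit} of $q$ in an open set $O\subset M$ is the set of points reached from $q$ within $O$ by finitely many integral curves of smooth sections of $T^cM$. Orbits are immersed submanifolds. The manifold $M$ is \emph{minimal} at $q$ if it contains no CR submanifold through $q$ of CR dimension $n$ and of dimension less than $\dim M$. In that case the orbit of $q$ in any neighborhood is open. Finite type implies minimality, but not conversely. By a theorem of Treves \cite[Chapter II]{Tr92}, the support of a continuous CR function on a locally embeddable CR manifold is a union of orbits. We need the following consequence, which is of Rad\'o type.

\begin{lemma}\label{rado}
Let $O$ be a locally embeddable CR manifold consisting of a single orbit, and let $u\not\equiv0$ be a smooth CR function on $O$. Then $\{u\ne0\}$ is connected and dense.
\end{lemma}

\begin{proof}
Let $\Omega$ be a component of $\{u\ne0\}$. The function equal to $u$ on $\Omega$ and to $0$ elsewhere is locally Lipschitz. Its differential vanishes almost everywhere outside $\Omega$, so it is CR. Its support $\overline\Omega$ is therefore all of $O$.
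\end{proof}

We shall use the Baouendi--Treves approximation theorem (\cite{BT81}, \cite[Chapter II]{Tr92}). If $U\subset M$ is a neighborhood of $p$, then for every sufficiently small compact neighborhood $E$ of $p$, each continuous CR function $u$ on $U$ is a uniform limit on $E$ of holomorphic polynomials. If $u$ is smooth, the convergence can be taken in $C^\infty$. Consequently $u$ has a continuous extension $\cE u$ to the polynomial hull $\widehat E$, holomorphic in the interior. The operator $\cE$ is linear and multiplicative, and $|\cE u|\le\sup_E|u|$. For smooth $u$ we have $\partial^\alpha\cE u=\cE\partial^\alpha u$ in the interior of $\widehat E$.

Let $\mathcal A_p$ be the set of analytic discs $A\colon\overline\Delta\to\C^N$ of class $C^{1,1/2}$ that are attached to $M$, satisfy $A(1)=p$, and are sufficiently close in norm to the constant disc. We say that $A$ has \emph{defect zero} if there is no nonzero map $\xi\colon\overline\Delta\to(\C^N)^*$ of class $C^{1,1/2}$, holomorphic in $\Delta$, such that $\xi(\zeta)$ is real on $T_{A(\zeta)}M$ for all $|\zeta|=1$. The following is due to Tumanov \cite{Tu88} and to Baouendi, Rothschild, and Tr\'epreau \cite{BRT94}; see also \cite[Chapters VI and VIII]{BER99}.

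\begin{theorem}\label{tumanov}
The set $\mathcal A_p$ is a Banach manifold. For $A\in\mathcal A_p$, the following are equivalent:
\begin{enumerate}
\item[(i)] $A$ has defect zero;
\item[(ii)] the map $\mathcal A_p\to M$, $B\mapsto B(-1)$, is a submersion at $A$;
\item[(iii)] the map $\mathcal A_p\to T_pM$, $B\mapsto iB'(1)$, is a submersion at $A$.
\end{enumerate}
If $M$ is minimal at $p$, then $\mathcal A_p$ contains arbitrarily small discs of defect zero.
\end{theorem}

For $v\in\C^N$ and small $\varepsilon>0$, define the connected open set
\[
\cW_M(p,v,\varepsilon):=\{q+tv'\colon q\in M,\ |q-p|<\varepsilon,\ |v'-v|<\varepsilon,\ 0<t<\varepsilon\}.
\]
We stress that $v$ may be tangent to $M$, or even zero. The next lemma is the usual disc-filling argument; we give the proof to make clear that it covers this case.

\begin{lemma}\label{wedge}
Let $A\in\mathcal A_p$ have defect zero, and let $E\subset M$ be a compact neighborhood of $A(\partial\Delta)$. Then $\cW_M(p,-A'(1),\varepsilon)\subset\widehat E$ for some $\varepsilon>0$.
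\end{lemma}

\begin{proof}
Put $v=-A'(1)$. Let $\rho$ be a defining function of $M$ and $\pi$ a smooth retraction onto $M$, so that $(\pi,\rho)$ is a local diffeomorphism at $p$. Since $M$ is generic, $d\rho_p(iT_pM)=\R^d$. By Theorem \ref{tumanov} there is a family $A_s\in\mathcal A_p$, $s\in\R^d$ near $0$, such that $A_0=A$ and $s\mapsto d\rho_p(-A_s'(1))$ is a local diffeomorphism. Solving Bishop's equation with parameters, we extend it to a family $A_{q,s}$ of discs attached to $E$, continuous in the $C^1$ norm, with $A_{q,s}(1)=q$ for $q\in M$ near $p$. As $t\to0^+$, the maps
\[
\Phi_t(q,s):=\big(\pi(A_{q,s}(1-t)),\ t^{-1}\rho(A_{q,s}(1-t))\big)
\]
converge uniformly to $\Phi_0(q,s)=(q,d\rho_q(-A_{q,s}'(1)))$. The point $(p,0)$ is an isolated preimage of $(p,d\rho_p(v))$ under $\Phi_0$, of local degree $\pm1$. Hence the image of $\Phi_t$ contains a fixed neighborhood of $(p,d\rho_p(v))$ for all small $t$. If $\varepsilon$ is small and $Z=q+tv'$ is as in the definition of $\cW_M(p,v,\varepsilon)$, then $(\pi(Z),t^{-1}\rho(Z))$ lies in that neighborhood. So $Z$ lies on one of the discs, and $Z\in\widehat E$.
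\end{proof}

\section{The non-transversality locus}\label{locus}

The aim of this section is the following description of the set where \eqref{trans} fails.

\begin{proposition}\label{orbits}
Suppose that $J$ is not flat at any point of an open set $O\subset M$. Then the set of points of $O$ where $h$ is not CR transversal is a union of CR orbits in $O$. In particular, $h$ is CR transversal on every open orbit in $O$.
\end{proposition}

The proof rests on a lemma in real analysis, in which $\partial^\alpha$ denotes ordinary partial derivatives.

\begin{lemma}\label{key}
Let $L$ be a smooth complex vector field near $0\in\R^s$. Let $a$ be a smooth real function and $b$ a smooth complex function such that $L(ab)=0$ and $ab$ is not flat at $0$. If $a$ vanishes at $0$ to order exactly $k\ge1$, then near $0$
\begin{equation}\label{ineq}
\sum_{|\alpha|<k}|L\partial^\alpha a|\le C\sum_{|\alpha|<k}|\partial^\alpha a|.
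\end{equation}
\end{lemma}

\begin{proof}
A change of coordinates, or multiplication of $a$ by a unit, multiplies the vector $(\partial^\alpha a)_{|\alpha|<k}$ by a smooth invertible matrix. It therefore does not affect \eqref{ineq}. Choose coordinates $(x,y)\in\R^{s-1}\times\R$ in which $a(0,y)$ has order $k$ and $b(0,y)$ has finite order. Apply the Malgrange preparation theorem \cite[\S7.5]{Ho} to $a$ and to $b$, and translate $y$ by a function of $x$. We may then assume that
\[
a=y^k+c_2(x)y^{k-2}+\dots+c_k(x),\qquad c_j(0)=0,
\]
and that $b$ is a monic polynomial in $y$. The hypothesis becomes $L(ab)=\kappa ab$ with $\kappa$ smooth. Let $l$ be the degree of $ab$ in $y$. By the division theorem,
\begin{equation}\label{division}
La=ga+r,\qquad r=\sum_{i<k}r_i(x)y^i,
\end{equation}
with $g$ and $r_i$ smooth. Put $\delta(x)=\max_j|c_j(x)|$, with $\delta=0$ if $k=1$. Since $\partial_y^{k-1}a=k!\,y$ and $\partial_y^{k-j}a=(k-j)!\,c_j+O(y)$, we have
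\begin{equation}\label{delta}
\delta(x)\le C\sum_{j<k}|\partial_y^ja(x,y)|.
\end{equation}

We claim that for each positive integer $Q$, uniformly in $x$ near $0$ and for all small $\tau>0$,
\begin{equation}\label{claim}
\delta(x)\le\tau^k\quad\Longrightarrow\quad\max_i|r_i(x)|\le C\tau^Q.
\end{equation}
Fix such $x$ and $\tau$. The roots of $a(x,\cdot)$ have modulus at most $2\tau$. Put $\eta=\tau^{Q+2}$. There are at most $kl$ distances between a root of $a(x,\cdot)$ and a root of $(ab)(x,\cdot)$, so we can choose a radius in $[\eta,2\eta]$ that differs from each of them by at least $\eta/(2kl)$. Let $\gamma\subset\C$ be the boundary of the union of the discs with this radius centered at the roots of $a(x,\cdot)$. Then $\gamma$ has length at most $C\eta$, and
\begin{equation}\label{lower}
|(ab)(x,\zeta)|\ge c\eta^l,\qquad|a(x,\zeta)|\ge c\eta^l,\qquad\zeta\in\gamma.
\end{equation}

Fix an integer $\nu>l(Q+2)$. Let a star denote the Taylor polynomial of degree $\nu$ at $(x,0)$, regarded as holomorphic on $\C^s$. Within distance $C\tau$ of $(x,0)$ we have
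\begin{equation}\label{taylor}
\begin{aligned}
L^*(a^*b^*)&=\kappa^*a^*b^*+O(\tau^\nu),\\
L^*a^*&=g^*a^*+r^*+O(\tau^\nu).
\end{aligned}
\end{equation}
On the line $\{x\}\times\C$, the polynomials $a^*,b^*,r^*$ agree with $a,b,r$.

For $\zeta\in\gamma$, let $\phi(\sigma)$, $\sigma\in\C$, $|\sigma|\le\tau$, be the holomorphic integral curve of $L^*$ with $\phi(0)=(x,\zeta)$. It stays within $C\tau$ of $(x,0)$. By \eqref{lower}, \eqref{taylor}, and Gronwall's inequality, the function $f=(a^*b^*)\circ\phi$ satisfies
\[
|f(\sigma)-f(0)|\le C\tau\big(|f(0)|+\tau^\nu\big)<|f(0)|.
\]
Thus $a^*\circ\phi$ has no zeros. Since also $|a^*\circ\phi|\le C\tau<1$, the function $-\log|a^*\circ\phi|$ is positive and harmonic. Harnack's inequality and \eqref{lower} give
\[
\left|\frac{L^*a^*}{a^*}(x,\zeta)\right|\le\frac2\tau\log\frac1{|a(x,\zeta)|}\le C\tau^{-2}.
\]
By the second identity in \eqref{taylor}, $|r/a|\le C\tau^{-2}$ on $\{x\}\times\gamma$. The rational function $r(x,\cdot)/a(x,\cdot)$ vanishes at infinity, and $\gamma$ encloses all its poles. By Cauchy's formula it is bounded on the unit circle by $C\eta\tau^{-2}=C\tau^Q$. This proves \eqref{claim}.

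Now take $Q=k^2$, and let $\varepsilon>\delta(x)$ be small. As $\delta$ is Lipschitz, \eqref{claim} gives $|r_i|\le C\varepsilon^k$ on the ball of radius $\varepsilon$ about $x$. The Taylor polynomial of $r_i$ of degree $k-1$ at $x$ obeys the same bound there, so
\[
|\partial^\alpha r_i(x)|\le C\varepsilon^{k-|\alpha|}\le C\varepsilon,\qquad|\alpha|<k.
\]
Let $\varepsilon$ decrease to $\delta(x)$. By \eqref{delta}, the derivatives of $r$ of order less than $k$ are bounded by the right side of \eqref{ineq}. Finally, \eqref{division} gives
\[
L\partial^\alpha a=\partial^\alpha(ga+r)+[L,\partial^\alpha]a,
\]
and $[L,\partial^\alpha]$ has order at most $|\alpha|$. This yields \eqref{ineq}.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{orbits}$]
Every smooth section of $T^cM$ has the form $X=\re L$ with $L$ a CR vector field, and $L(ab)=LJ=0$. Suppose that $a$ vanishes at $q\in O$, to order $k$. Since $a$ is real, $X\partial^\alpha a=\re L\partial^\alpha a$. By Lemma \ref{key} and Gronwall's inequality, all $\partial^\alpha a$ with $|\alpha|<k$ vanish near $q$ on the integral curve of $X$ through $q$. Hence the non-transversality locus meets each integral curve in an open and closed set of times, and so it is a union of orbits. It has no interior, because $J$ vanishes on it.
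\end{proof}

\section{Proof of Theorem~\ref{main}}

We first restrict $h$ to a proper mapping that does not reverse orientation.

\begin{lemma}\label{restrict}
Under the hypotheses of Theorem \ref{main}, there are oriented open neighborhoods $U$ of $p$ and $U'$ of $p'$, with $U'$ connected, such that $h\colon U\to U'$ is proper, its real Jacobian is nonnegative, and its regular points are dense.
\end{lemma}

\begin{proof}
Fix an oriented coordinate ball about $p'$. Each $q\in K$ has an orientable open neighborhood $O_q$ that is mapped into this ball and consists of a single orbit. By Lemma \ref{rado}, either $J\equiv0$ on $O_q$, or $\{J\ne0\}$ is connected and dense in $O_q$. The second alternative holds for $q=p$, hence for all $q$, since $K$ is connected. Orient $O_q$ so that the real Jacobian is nonnegative. These orientations agree on overlaps, so they orient $O=\bigcup O_q$.

The fiber $F=h^{-1}(p')$ is locally compact and $K$ is a compact component of it. So $K$ lies in a compact, relatively open subset of $F$ contained in $O$. Hence there is an open set $V\Subset O$ with $K\subset V$ and $\partial V\cap F=\emptyset$. Take for $U'$ a small ball about $p'$ that misses $h(\partial V)$, and put $U=V\cap h^{-1}(U')$.
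\end{proof}

Let $m\ge1$ be the degree of $h\colon U\to U'$. The regular values form a dense open set whose preimage is dense in $U$, and each of them has exactly $m$ preimages. For a function $f$ on $U$ and a regular value $W$, put
\[
\Nm(f)(W):=\prod_{q\in U,\ h(q)=W}f(q).
\]
At this stage the other fibers could be infinite. We deal with them by inserting the factor $J$.

\begin{lemma}\label{norm}
If $u$ is a smooth CR function on $U$, then $\Nm(Ju)$ extends to a continuous CR function on $U'$.
\end{lemma}

\begin{proof}
Products of continuous CR functions are CR, by the approximation theorem. By Newton's identities it thus suffices to show that
\[
S(W):=\sum_{q\in U,\ h(q)=W}J(q)f(q),\qquad W\in U',
\]
is continuous and CR for each smooth CR function $f$. The regular points of a fiber persist in nearby fibers. So there are at most $m$ of them, and they move continuously. By properness, as $W\to W^0$ the remaining points of $h^{-1}(W)$ approach the critical points of $h^{-1}(W^0)$, where $J=0$. At most $m$ of them contribute to the sum. Thus $S$ is continuous.

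Write $dW=dW_1\wedge\dots\wedge dW_N$, and similarly $dZ$. If $\psi$ is a smooth $(n-1)$-form with compact support in $U'$, then $h^*\psi$ has compact support in $U$. Since the real Jacobian is nonnegative, the change of variables formula gives
\[
\int_{U'}S\,dW\wedge d\psi=\int_UJ^2f\,dZ\wedge d(h^*\psi)=\pm\int_Ud\big(J^2f\,dZ\wedge h^*\psi\big)=0.
\]
These are the tangential Cauchy--Riemann equations for $S$ in weak form.
\end{proof}

We shall say that $h$ is \emph{integral} at $p$ if, for some $v\in\C^N$, there are sets
\[
\cW=\cW_M(p,v,\varepsilon),\qquad\cW'=\cW_{M'}(p',w,\varepsilon'),\qquad w:=h'(p)v,
\]
with the following two properties.
\begin{enumerate}
\item[(I1)] There is a holomorphic mapping $H\colon\cW\to\cW'$ such that each $\partial^\alpha H$ is bounded, and $\partial^\alpha H(q+tv')\to\partial^\alpha h(q)$ as $t\to0^+$ along the segments defining $\cW$.
\item[(I2)] There are monic polynomials $P_j(W,X)$ in $X$, of some degree $m$, whose coefficients are bounded holomorphic functions of $W\in\cW'$, such that
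\[
P_j(H(Z),Z_j)=0,\qquad Z\in\cW,\quad j=1,\dots,N.
\]
\end{enumerate}
Note that, by Taylor's formula, the conditions on $\partial^\alpha H$ in (I1) imply
\begin{equation}\label{expansion}
H(q+tv')=h(q)+t\,h'(q)v'+O(t^2).
\end{equation}

\begin{proposition}\label{integral}
Under the hypotheses of Theorem \ref{main}, $h$ is integral at $p$.
\end{proposition}

\begin{proof}
Choose compact neighborhoods $E\subset U$ of $p$ and $E'\subset U'$ of $p'$ on which the approximation theorem applies, with $h(E)$ in the interior of $E'$. Put $H=\cE h$. Then $H(\widehat E)\subset\widehat{E'}$, because $P\circ H=\cE(P\circ h)$ for every polynomial $P$.

By Theorem \ref{tumanov} there is an arbitrarily small disc $A\in\mathcal A_p$ of defect zero. Condition (ii) of that theorem is open, and regular points are dense, so we may arrange that $J(A(-1))\ne0$. The disc $H\circ A$ is small and attached to $M'$. It too has defect zero. Indeed, suppose that $\xi$ is holomorphic, and real on $TM'$ along the boundary of $H\circ A$. Then $\xi\cdot((\cE h')\circ A)$ is holomorphic, and real on $TM$ along the boundary of $A$, so it is zero. The determinant of $(\cE h')\circ A$ does not vanish at $-1$, and hence $\xi=0$.

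Put $v=-A'(1)$. Differentiating along the unit circle gives $-(H\circ A)'(1)=h'(p)v=w$. By Lemma \ref{wedge}, applied to both discs, we have $\cW\subset\widehat E$ and $\cW'\subset\widehat{E'}$ for small $\varepsilon,\varepsilon'$. The derivatives $\partial^\alpha H=\cE\partial^\alpha h$ are continuous on $\widehat E$. By \eqref{expansion}, $H(\cW)\subset\cW'$ after shrinking $\varepsilon$. This proves (I1).

By Lemma \ref{norm}, $Q_j(\cdot,X):=\Nm\big(J\cdot(X-Z_j)\big)$ is a polynomial of degree $m$ in $X$ whose coefficients are continuous CR functions on $U'$. Its leading coefficient is $\lambda=\Nm(J)$, which is nonzero at every regular value. For all $l\ge1$,
\[
Q_j(\cdot,X)^l=\Nm\big(J\cdot(X-Z_j)^l\big)\,\lambda^{l-1}.
\]
For $|X|=1$ the first factor on the right is bounded on $E'$ by $C^l$. Apply $\cE$, take $l$-th roots, and let $l\to\infty$. We obtain
\[
|\cE Q_j(W,X)|\le C|\cE\lambda(W)|,\qquad W\in\widehat{E'},\ |X|=1.
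\]
The function $\cE\lambda$ is not identically zero on the connected set $\cW'$, since the closure of $\cW'$ contains regular values. By Riemann's extension theorem, $P_j:=\cE Q_j/\cE\lambda$ is monic with bounded holomorphic coefficients on $\cW'$.

The function $\cE Q_j(H(Z),Z_j)$ is a uniform limit of polynomials on $\widehat E$. It vanishes on $E$, hence on $\widehat E$. Moreover, $(\cE\lambda)\circ H$ is not identically zero on $\cW$, because its boundary value $\lambda\circ h$ is nonzero on a dense set. Dividing, we obtain (I2).
\end{proof}

The equations in (I2) prevent the Jacobian from being small. We state this in a form that will be used again in the next section.

\begin{lemma}\label{jacobian}
Let $0<r\le1$, $C_0\ge1$, and $|Z^0|\le C_0$. Let $H\colon B(Z^0,r)\to\C^N$ be holomorphic with $\|H'\|\le C_0$, and put $W^0=H(Z^0)$. Suppose that $P_j(H(Z),Z_j)=0$ near $Z^0$ for $j=1,\dots,N$, where the $P_j$ are monic of degree $m$ with coefficients holomorphic and bounded by $C_0$ on $B(W^0,r)$. Then
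\[
\sup_{B(Z^0,r)}|\det H'|\ge cr^{mN},
\]
where $c>0$ depends only on $C_0$, $m$, and $N$.
\end{lemma}

\begin{proof}
The identities extend to $B(Z^0,r/C_0)$. Put $s=r/(8NC_0)$. Choose $s_j\in[s,2s]$ so that the circle $|X-Z^0_j|=s_j$ is at distance at least $s/(2m)$ from the roots of $P_j(W^0,\cdot)$. Let $\Pi$ be the polydisc with center $Z^0$ and radii $s_j$. Then $H(\overline\Pi)\subset B(W^0,r/2)$, and Cauchy's estimates give, on $\overline\Pi$,
\[
|P_j(W^0,Z_j)|=|P_j(W^0,Z_j)-P_j(H(Z),Z_j)|\le Cr^{-1}|H(Z)-W^0|.
\]
At each point of $\partial\Pi$, the left side is at least $(s/2m)^m$ for some $j$. Hence $|H-W^0|\ge c_1r^{m+1}$ on $\partial\Pi$. Let $B'=B(W^0,c_1r^{m+1})$. The holomorphic mapping $H\colon\Pi\cap H^{-1}(B')\to B'$ is proper, and therefore surjective. So $\int_\Pi|\det H'|^2\ge cr^{2N(m+1)}$, which proves the lemma.
\end{proof}

To bound the multiplicity, we use the fact that a wedge is much wider in the complex tangential directions than in the normal ones.

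\begin{lemma}\label{multiplicity}
If $h$ is integral and CR transversal at $p$, then $h$ has finite multiplicity at $p$.
\end{lemma}

\begin{proof}
We first show that, for small $t>0$ and every connected set $\Gamma\ni p$ in a small neighborhood of $p$ in $M$,
\begin{equation}\label{diameter}
\sup_\Gamma|h-p'|\le t^{3/2}\quad\Longrightarrow\quad\diam\Gamma\le Ct^{1/(2m)}.
\end{equation}
Put $W^0=p'+tw$. For small $e\in T^c_{p'}M'$ we have $\dist(p'+e,M')\le C|e|^2$. Therefore
\begin{equation}\label{box}
\{W^0+e+y\colon e\in T^c_{p'}M',\ |e|<c\sqrt t,\ |y|<ct\}\subset\cW'.
\end{equation}
By \eqref{trans2}, there is a continuous map $q\mapsto v(q)\in\C^N$ near $p$ such that $v(p)=v$ and
\[
e(q):=h'(q)v(q)-w\in T^c_{p'}M'.
\]
For $q\in\Gamma$, put $Z(q)=q+tv(q)\in\cW$. By \eqref{expansion},
\[
H(Z(q))=W^0+te(q)+O(t^{3/2}).
\]
It follows from \eqref{box} that $\cW'$ contains the disc $W^0+\zeta(H(Z(q))-W^0)$, $|\zeta|<c/\sqrt t$. Apply the Schwarz lemma on this disc to the coefficients of $P_j$. With (I2), this gives
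\[
|P_j(W^0,Z_j(q))|\le C\sqrt t.
\]
Thus the connected set $Z_j(\Gamma)$ is covered by $m$ discs of radius $Ct^{1/(2m)}$. Since $Z(q)=q+O(t)$, this proves \eqref{diameter}.

Suppose now that the multiplicity is infinite. A proper ideal of infinite codimension in $\C[[Z-p]]$ is contained in a prime ideal of dimension one, and so vanishes on a nonconstant formal curve $\gamma(s)$ with $\gamma(0)=p$. Let $k$ be the order of $\gamma-p$. Truncate $\gamma$ at a degree $Q>3mk$ to get a polynomial curve $\gamma_Q$ with $\tilde h(\gamma_Q(s))-p'=O(s^Q)$. By \eqref{distance}, $\dist(\gamma_Q(s),M)=O(s^Q)$. Projecting the arc $\gamma_Q([0,s])$ to $M$, we obtain a connected set $\Gamma\ni p$ with
\[
\diam\Gamma\ge cs^k,\qquad\sup_\Gamma|h-p'|\le Cs^Q.
\]
Then \eqref{diameter} gives $s^k\le Cs^{Q/(3m)}$, which is false for small $s$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
By Proposition \ref{integral}, $h$ is integral at $p$. For small $t$ put $Z^0=p+tv$. In view of \eqref{expansion}, we have $B(Z^0,ct)\subset\cW$ and $B(H(Z^0),ct)\subset\cW'$. By Lemma \ref{jacobian},
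\[
\sup_{|v'-v|<\varepsilon}|\det H'(p+tv')|\ge ct^{mN}.
\]
If $J$ were flat at $p$, then (I1) and Taylor's formula along the segments from $p$ would make the left side $O(t^k)$ for every $k$. So $J$ is not flat at $p$, nor at any point of a neighborhood $O$ of $p$. The orbit of $p$ in $O$ is open, and Proposition \ref{orbits} shows that $h$ is CR transversal at $p$. By Lemma \ref{multiplicity} the multiplicity is finite, and $K=\{p\}$ by \eqref{loj}.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{finite}$]
If $h$ is finite-to-one near $p$, then $K=\{p\}$, and the constant rank theorem shows that the germ of $J$ is not zero. Hence Theorem \ref{main} applies. The converse was noted after \eqref{loj}.
\end{proof}

\section{Proof of Theorem~\ref{compact}}

In this section $M$ is a compact connected hypersurface, bounding a domain $D$. We may assume that $M'$ is connected. By the Hartogs--Bochner theorem, $h$ extends to a holomorphic mapping $H$ on $D$ that is smooth on $\overline D$. The set $V=\{Z\in D\colon\det H'(Z)=0\}$ is a proper subvariety.

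It is well known that $M$ is a single orbit. Indeed, the orbits that are not open are immersed complex hypersurfaces, their union is compact, and $|Z|^2$ cannot attain a maximum on it. The same argument applies to any connected finite covering of $M$.

\begin{lemma}\label{degree}
The hypersurface $M'$ equals $h(M)$, and so bounds a domain $D'$. Moreover, $H(\overline D)\subset\overline{D'}$, $H(D\setminus V)\subset D'$, and $H\colon H^{-1}(D')\to D'$ is proper.
\end{lemma}

\begin{proof}
Consider the double covering of $M$ formed by the orientations of the line bundle $\operatorname{Hom}(\det TM,h^*\det TM')$. On it the sign of the real Jacobian of $h$ is well defined, and it is reversed by the deck transformation. If the covering were connected, this would contradict Lemma \ref{rado}. So the covering is trivial and, again by Lemma \ref{rado}, the real Jacobian does not change sign. It follows that the number of preimages of a regular value is the same throughout each coordinate ball of $M'$. It is therefore a positive constant, and $h(M)=M'$.

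For $W\notin M'$, the fiber $H^{-1}(W)$ is a compact subvariety of $D$, hence finite. The number of its points, counted with multiplicity, is $\deg h$ times the winding number of $M'$ about $W$. This is zero when $W\notin\overline{D'}$. So $H(\overline D)\subset\overline{D'}$. Since $H$ is open on $D\setminus V$, it maps this set into $D'$. Properness over $D'$ follows from $H(M)\subset M'$.
\end{proof}

Taking the product of $X-Z_j$ over the fibers, we obtain monic polynomials $P_j(W,X)$ with bounded holomorphic coefficients on $D'$ such that
\begin{equation}\label{global}
P_j(H(Z),Z_j)=0,\qquad Z\in H^{-1}(D').
\end{equation}
At a nonminimal point there are no small discs of defect zero. We use instead the envelope of holomorphy of $D'$, together with the device of translating along a normal, which is familiar from \cite{KR81}.

\begin{lemma}\label{notflat}
The Jacobian $J$ is not flat at any point $p\in M$.
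\end{lemma}

\begin{proof}
For $W\in D'$, let $R(W)$ be the Euclidean boundary distance of $W$ in the envelope of holomorphy of $D'$, which is a pseudoconvex Riemann domain. Then $R\ge\dist(\cdot,M')$, the function $R$ is $1$-Lipschitz along segments in $D'$, and $-\log R$ is plurisubharmonic. The germ at $W$ of a bounded holomorphic function on $D'$ continues to $B(W,R(W))$ with the same bound.

Let $\nu,\nu'$ be the inner unit normals at $p,p'$. For $W\in\overline{D'}$ near $p'$ and all small $\varepsilon>0$, we have $W+\varepsilon\nu'\in D'$ and $R(W+\varepsilon\nu')\ge\varepsilon/2$. Hence, on a fixed neighborhood of $p$ in $D$, the functions
\[
u_\varepsilon(Z):=\log\frac{\varepsilon}{2R(H(Z)+\varepsilon\nu')}
\]
are plurisubharmonic and nonpositive. For $Z\notin V$ and $\Lambda>1$, the Lipschitz property gives
\begin{equation}\label{two}
\begin{aligned}
R(H(Z))\le\varepsilon\quad&\Longrightarrow\quad u_\varepsilon(Z)\ge-\log4,\\
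R(H(Z))>\Lambda\varepsilon\quad&\Longrightarrow\quad u_\varepsilon(Z)\le-\log(2\Lambda-2).
\end{aligned}
\end{equation}
Fix $\Lambda$ so large that $\frac12\,5^{-2N}\log(2\Lambda-2)>\log4$.

For small $t_0$, put $t_k=(9/10)^kt_0$ and $B_k=B(p+t_k\nu,t_k/10)$. If $Z\in B_{k+1}$, then
\[
B_k\subset B(Z,t_k/2)\subset B(p+t_k\nu,7t_k/10)\subset D.
\]
Choose a small $\varepsilon_0>0$ such that $R\circ H>\varepsilon_0$ on at least half of $B_0$, in measure, and put $\varepsilon_k=\Lambda^{-k}\varepsilon_0$. Suppose that $R\circ H>\varepsilon_k$ on at least half of $B_k$. If $Z\in B_{k+1}\setminus V$ and $R(H(Z))\le\varepsilon_{k+1}$, then \eqref{two} and the sub-mean value inequality on $B(Z,t_k/2)$ give
\[
-\log4\le u_{\varepsilon_{k+1}}(Z)\le-\tfrac12\,5^{-2N}\log(2\Lambda-2),
\]
a contradiction. By induction, $R\circ H>\varepsilon_k$ on $B_k\setminus V$ for every $k\ge1$.

We can now apply Lemma \ref{jacobian} to \eqref{global} at a point of $B_k\setminus V$, with $r=\min(t_k/10,\varepsilon_k)$. This radius is bounded below by a fixed power of $t_k$. So $|\det H'|\ge ct_k^{C}$ at some point of $D$ within distance $2t_k$ of $p$. Since $\det H'$ is smooth on $\overline D$ and has the same Taylor series at $p$ as $J$, the lemma follows.
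\end{proof}

\begin{proof}[Proof of Theorem $\ref{compact}$]
Since $M$ is a single orbit, Lemma \ref{notflat} and Proposition \ref{orbits} show that $h$ is CR transversal everywhere. Let $v$ be the inner normal at $p\in M$. By transversality and the inclusion $H(\overline D)\subset\overline{D'}$, the vector $h'(p)v$ points strictly into $D'$. Then \eqref{global} shows that $h$ is integral at $p$, with $\cW\subset D$ and $\cW'\subset D'$. By Lemma \ref{multiplicity}, the multiplicity at $p$ is finite.

Finally, transversality shows that $H$ maps all points of $D$ near $M$ into $D'$. So for $W\in M'$ the variety $H^{-1}(W)\cap D$ is compact, hence finite. At any of its points $H$ would be open, contradicting $H(D)\subset\overline{D'}$. Thus $H^{-1}(D')=D$, and $H\colon D\to D'$ is proper.
\end{proof}

\section{Proof of Theorem~\ref{structure}}

We use only that $h$ is CR transversal and has finite multiplicity $\mu$ at $p$. Assume that $p=p'=0$, and let $B$ be a small ball about $0$ on whose closure \eqref{distance} and \eqref{loj} hold.

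\begin{proof}[Proof of \textup{(a)}]
The Taylor polynomial of $\tilde h$ of any degree greater than $\mu$ is a holomorphic mapping of multiplicity $\mu$. By \eqref{loj}, the linear homotopy between it and $\tilde h$ has no zeros on small spheres. Hence $\tilde h|_B$ has degree $\mu$ over every point near $0$. Let $U'$ be a small ball about $0$ in $M'$, and put $U=B\cap h^{-1}(U')$. Then $h\colon U\to U'$ is proper. By \eqref{distance}, every preimage under $\tilde h|_B$ of a point of $U'$ lies in $M$, so $h(U)=U'$. At points of $M$ the differential of $\tilde h$ is complex linear. Thus every point of a regular fiber has local degree $+1$, and such a fiber has exactly $\mu$ points.

The same reasoning applies at all points near $p$, so $h$ is open. If a fiber had more than $\mu$ points, then so would the nearby regular fibers.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Let $\beta$ be the $\bar\partial$-closed $(0,N-1)$-form on $\C^N\setminus\{0\}$ for which $dW\wedge\beta$ is the Bochner--Martinelli kernel. Given $u\in\mathcal{CR}_0(M)$, shrink $B$ so that $\tilde u$ is defined on $\overline B$. For $W\in M'$ near $0$, put
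\[
\omega_W=\tilde u\,dZ\wedge(\tilde h-W)^*\beta,\qquad\Res[u](W)=\int_{\partial B}\omega_W-\int_Bd\omega_W.
\]
Every term of $d\omega_W$ contains a factor $\bar\partial\tilde u$ or $\bar\partial\tilde h_j$, and these are flat along $M$. By \eqref{distance}, $|\tilde h-W|\ge c\dist(\cdot,M)$. Therefore $d\omega_W$, extended by zero on $M$, is smooth in $(Z,W)$, and $\Res[u]$ is smooth.

By Stokes' theorem, $\Res[u](W)$ is the limit of the integrals of $\omega_W$ over shrinking spheres about the finitely many points of the fiber. By \eqref{loj} at these points, the limit is unchanged if $\tilde u$ and $\tilde h$ are replaced by Taylor polynomials of high degree. So $\Res[u](W)$ is the sum of the corresponding Grothendieck residues \cite[Chapter 5, \S1]{GH78}. In particular, at a regular value with fiber $q_1,\dots,q_\mu$,
\begin{equation}\label{residue}
\Res[u](W)=\sum_{k=1}^\mu\frac{u(q_k)}{J(q_k)}.
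\end{equation}
Thus $\Res[u]$ is CR on a dense open set, and hence $\Res[u]\in\mathcal{CR}_0(M')$.

Let $e_1,\dots,e_\mu$ be polynomials forming a basis of $\C[[Z]]$ modulo the ideal generated by the Taylor series of $h$. By the local duality theorem \cite[Chapter 5, \S1]{GH78}, the matrix $G=(\Res[e_ie_j])$ is invertible at $0$. Define $c_1,\dots,c_\mu\in\mathcal{CR}_0(M')$ by
\begin{equation}\label{system}
\sum_ic_i\Res[e_ie_j]=\Res[ue_j],\qquad j=1,\dots,\mu.
\end{equation}
At a regular value $W$ near $0$, formula \eqref{residue} and the invertibility of $G$ show that the matrix $(e_i(q_k))$ is invertible. Hence \eqref{system} is equivalent there to $u(q_k)=\sum_ic_i(W)e_i(q_k)$ for all $k$. By density, $u=\sum_i(c_i\circ h)e_i$, and this identity determines the $c_i$ uniquely.
\end{proof}

\section{Proof of claim in Example \ref{ex}}\label{example}

Off the negative imaginary axis, $|\arg(-iw)^{-1/3}|<\pi/3$, so the exponential in the definition of $E$ has modulus at most $\exp(-\frac12|w|^{-1/3})$. Hence $E$ and $|w|^{-2}E$ are smooth, and flat at $w=0$. Thus
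\[
\rho=\im w-|z_1|^2-|w|^{-2}\im(z_2E(w))
\]
defines a smooth hypersurface $M$ whose Levi form is nonzero near $0$. In particular, $M$ is of finite type there.

On $M$ near $0$ we have $\im w\ge-|w|^2$. So $E$ is holomorphic and nonzero near each point of $M$ with $w\ne0$, and it is flat at the remaining points. Therefore $h$ is a smooth CR mapping, and $\jac h=-E(w)\not\equiv0$. With $\rho'=\im W_3-|W_2|^2(\im W_2-|W_1|^2)$, we have
\[
\rho'(z_1,w,z_2E(w))=-|w|^2\rho,
\]
so $h(M)\subset M'$. The image of $h'(0)$ is $\{W_3=0\}=T^c_0M'$, and hence $h$ is not transversal at $0$. This proves the claim.

\end{document}
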